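\documentclass[11pt,twoside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Aut}{{\rm Aut}}
\newcommand{\Amp}{{\rm Amp}}
\newcommand{\Nef}{{\rm Nef}}
\newcommand{\Supp}{{\rm Supp}\,}
\newcommand{\vol}{{\rm vol}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\kf}{{\mathcal F}}
\newcommand{\kp}{{\mathcal P}}
\newcommand{\kx}{{\mathcal X}}
\newcommand{\ky}{{\mathcal Y}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}

\begin{document}

\title[]{Finiteness of fibrations on Calabi--Yau varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}\noindent
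A Calabi--Yau variety can be fibred in infinitely many ways, but according to the Kawamata--Morrison cone conjecture its automorphism group should permute these fibrations with finitely many orbits. This is known in dimension three. We prove it in dimensions four and five and, in arbitrary dimension, for all fibrations whose base or whose fibre has dimension at most two. The argument compares different fibrations of the same variety, and so avoids the open problem of bounding Calabi--Yau fibres of dimension three or more. Beyond dimension four it uses the recently announced existence of good minimal models.
\end{abstract}

\maketitle

In how many ways can a given Calabi--Yau variety be fibred? We first recall the expected answer and what is known about it.

\subsection{} We work over $\CC$. A \emph{Calabi--Yau variety} is a projective variety $X$ of dimension $n\geq3$ with canonical singularities and $K_X\sim0$, such that no quasi-\'etale cover of $X$ carries a non-zero reflexive $p$-form with $0<p<n$. The main examples are the projective manifolds with holonomy ${\rm SU}(n)$. A \emph{contraction} is a surjective morphism $f\colon X\to Y$ of normal projective varieties with connected fibres. It is a \emph{fibration} if $0<\dim Y<\dim X$. Contractions that differ by an isomorphism of the target are identified.

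The number of fibrations can be infinite in every dimension. Schoen's threefolds and their higher-dimensional analogues \cite{GLW} map onto a rational elliptic surface, and each of the infinitely many conic bundles on this surface gives a fibration over $\PP^1$. The cone conjecture of Morrison \cite{Mor} and Kawamata \cite{Kaw} predicts that automorphisms always account for such behaviour: \emph{the fibrations of $X$ should form finitely many orbits under $\Aut(X)$}. In Totaro's formulation \cite{Tot} this is an explicit part of the conjecture.

\subsection{} For threefolds, the question was studied by Oguiso and Peternell \cite{OP}, Oguiso and Sakurai \cite{OS}, and Oguiso \cite{Og}, and it was settled by F.\ Xu \cite{Xu3}. A proof of the whole cone conjecture in dimension three has been announced in \cite{Li3}.

In higher dimension there are strong boundedness results for special fibres. Engel, Filipazzi, Greer, Mauri, and Svaldi \cite{EFGMS} bound abelian and K3 fibrations birationally, and Filipazzi and Xu \cite{FX} bound the elliptic Calabi--Yau fourfolds that are not of product type. Xu \cite{XuRC} has also proved the cone conjecture for rationally connected klt Calabi--Yau pairs, given good minimal models.

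However, a fourfold may be fibred in Calabi--Yau threefolds, and it is not known whether these form a bounded family. Our main result shows that finiteness can be obtained without solving this problem.

\begin{thm}\label{thm:main}
Let $X$ be a Calabi--Yau variety of dimension at most five. Then, up to the action of $\Aut(X)$, there are only finitely many fibrations $X\to Y$.
\end{thm}

The same holds for sixfolds that admit a fibration over a curve or a surface, and for sevenfolds that admit one over a surface, see Corollary \ref{cor:67}. Theorem \ref{thm:main} is a special case of the following result, which is valid in all dimensions.

\begin{thm}\label{thm:all}
Let $X$ be a Calabi--Yau variety of dimension $n$. Then, up to the action of $\Aut(X)$, there are only finitely many fibrations $X\to Y$ with $\dim Y\leq 2$ or $\dim Y\geq n-2$.
\end{thm}

\subsection{} A fibration $g\colon X\to Z$ singles out the face $g^*\Nef(Z)$ of the nef cone of $X$. The stabilizer of this face is the group $\Aut(X,g)$ of automorphisms of $X$ that descend to $Z$. Let $\Nef^+(Z)$ be the convex cone spanned by the rational nef classes. One step of the proof establishes the covering statement of the cone conjecture on every such face. Nothing is assumed about the fibres.

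\begin{thm}\label{thm:face}
Let $g\colon X\to Z$ be a fibration of a Calabi--Yau variety. Then there is a rational polyhedral cone $\Pi\subset\Nef^+(Z)$ with $\Aut(X,g)\cdot\Pi=\Nef^+(Z)$. In particular, the fibrations of $X$ that factor through $g$ form finitely many orbits under $\Aut(X,g)$.
\end{thm}

The link between small bases and small fibres is an elementary dichotomy, Proposition \ref{prop:dich}. Either all fibrations with base of dimension at most $m$ factor through a single fibration, or each of them factors through a fibration with fibres of dimension at most $m$. For $m=2$, fibres of large dimension are therefore met in only one fixed family at a time.

\subsection{} The proofs rest on several deep results, which are stated where they are needed. The passage from boundedness to finiteness uses the period map. This method was applied by Szendr\H{o}i \cite{Sz} to Calabi--Yau threefolds and by Huybrechts \cite{Huy} to hyperk\"ahler manifolds, and we need the general version due to Serebrennikov \cite{Ser}. Boundedness itself comes from \cite{Bir,EFGMS,XuRC,Zhu}.

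Some of the techniques also have precedents. The use of the relative cone conjecture in Section \ref{sec:small} follows Filipazzi, Hacon, and Svaldi \cite{FHS}, see also \cite{EFGMS,FX}. The strategy of studying contractions of the base and then lifting its automorphisms appears for threefolds in \cite{OS}. The deduction of liftability from the finiteness of marked contractions is taken from \cite[Thm.\ 5.4]{Xu3} and \cite[Lem.\ 2.7]{XuRC}. Finally, the dichotomy generalizes the familiar remark that two pencils on a Calabi--Yau threefold combine to an elliptic fibration.

Several of the inputs are recent preprints. Moreover, the results of \cite{XuRC} assume the existence of good minimal models, which we need in dimension at most $n-1$. For $n=4$ this is classical. For $n\geq5$ we rely on \cite{OAI,HJL}, see Remark \ref{rem:gmm}.

\section{Finiteness in bounded families}\label{sec:bdd}

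This section explains how a bound for the degree of a fibration leads to finiteness, and it collects the criteria by which such bounds will be obtained.

\subsection{}\label{sec:conv} By the rigidity lemma \cite[Lem.\ 1.15]{Deb}, a contraction $f$ factors through a contraction $g$ if and only if $f$ contracts every curve that $g$ contracts. In particular, $f\colon V\to Y$ is determined by the numerical class of $f^*H$ for any ample $H$ on $Y$. The \emph{relative dimension} of $f$ is $\dim V-\dim Y$. We write $N^1(V)$ for the real vector space spanned by the numerical classes of Cartier divisors.

A \emph{crepant model} of a Calabi--Yau variety $X$ is a projective variety birational to $X$ with canonical singularities and trivial canonical divisor. It is a \emph{minimal model} if it is $\QQ$-factorial and terminal. Every crepant model is the target of a birational contraction from a minimal model \cite{BCHM}, and any two minimal models are isomorphic in codimension one.

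Minimal models of $X$ are again Calabi--Yau varieties. Indeed, the condition on forms depends only on the complement of a subset of codimension two, so it suffices to consider a minimal model $X^t\to X$. A quasi-\'etale cover of $X^t$ induces, by Stein factorization, a quasi-\'etale cover of $X$. A non-zero reflexive form on the former yields one on the latter.

Following \cite{Xu3}, a \emph{marked contraction} $(f\colon V\to Y,H)$ is a contraction together with a very ample divisor $H$ on $Y$. Two of them are \emph{isomorphic} if some isomorphism $V\cong V'$ identifies the numerical classes of $f^*H$ and $f'^*H'$. Such an isomorphism descends to an isomorphism $Y\cong Y'$. A set of marked contractions with $\dim V=n$ is \emph{bounded} if there is an integer $c$ such that every $V$ carries a very ample divisor $L$ with
\begin{equation}\label{eqn:bdd}
L^n\leq c\quad\text{and}\quad f^*H\cdot L^{n-1}\leq c.
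\end{equation}
We always choose $H$ general in its linear system, so that $f^*H$ is reduced. Then (\ref{eqn:bdd}) holds whenever the couples $(V,\Supp f^*H)$ are log bounded in the usual sense.

\subsection{} The input from the theory of periods is the following consequence of \cite[Thm.\ 3.21 and 4.3]{Ser}. We quote it in the form given in \cite[Thm.\ 2.8]{XuRC}, with empty boundary.

\begin{thm}[Serebrennikov]\label{thm:Ser}
Let $X_0$ be a projective $\QQ$-factorial klt variety with $K_{X_0}\sim_\QQ0$. Let $\kx\to S$ be a projective morphism with connected fibres between normal varieties. Then there is a morphism of finite type $T\to S$ such that:
\begin{itemize}
\item[(i)] its image contains every closed point $s$ for which $\kx_s$ is isomorphic to $X_0$ in codimension one;
\item[(ii)] over each connected component $T_i$ of $T$, the pulled back family is a product $V_i\times T_i$.
\end{itemize}
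\end{thm}

\begin{prop}\label{prop:finite}
Let $X_0$ be a projective variety with canonical singularities and $K_{X_0}\sim0$. Consider a bounded set of marked contractions $(f\colon V\to Y,H)$ in which every $V$ is isomorphic to $X_0$ in codimension one. Then this set contains only finitely many isomorphism classes.
\end{prop}

\begin{proof}
After passing to a small $\QQ$-factorialization, we may assume that $X_0$ is $\QQ$-factorial. Choose $L$ as in (\ref{eqn:bdd}). Since $h^0(V,L)\leq L^n+n$, the divisor $L$ embeds $V$ in $\PP^{c+n-1}$ as a normal subvariety of degree at most $c$. Such subvarieties are parametrized by a subscheme of finite type of the Hilbert scheme. Stratify it into finitely many smooth varieties, and apply Theorem \ref{thm:Ser} to the universal family over each of them.

We obtain finitely many products $V_i\times T_i$, each with a line bundle, such that every $(V,L)$ occurs as a fibre. As $T_i$ is connected, the numerical class $\ell_i\in N^1(V_i)$ of this line bundle is the same on all fibres. Hence, $(V,[L])\cong(V_i,\ell_i)$ for some $i$.

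Under this isomorphism, $f^*H$ becomes a nef Cartier class $x$ with $x\cdot\ell_i^{n-1}\leq c$. By the Hodge index theorem, the linear form $x\mapsto x\cdot\ell_i^{n-1}$ is positive on $\Nef(V_i)\setminus\{0\}$. So $x$ is a lattice point of a fixed compact set, which leaves finitely many possibilities.
\end{proof}

\subsection{} To verify (\ref{eqn:bdd}), we use a special case of the main theorem of H.\ Zhu \cite{Zhu}. For fibres of irregularity zero it is due to Jiang, Jiao, and M.\ Zhu \cite{JJZ}.

\begin{thm}[Zhu]\label{thm:Zhu}
Fix $n,v,r$. Consider the marked fibrations $(f\colon V\to Y,H)$ such that:
\begin{itemize}
\item[(i)] $V$ has dimension $n$, canonical singularities, and $K_V\sim0$;
\item[(ii)] there is an $f$-ample $\QQ$-Cartier Weil divisor $A$ with $\vol(A|_F)\leq v$ on the general fibre $F$;
\item[(iii)] $H^{\dim Y}\leq r$.
\end{itemize}
Then the couples $(V,\Supp f^*H)$ are log bounded. In particular, these marked fibrations form a bounded set.
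\end{thm}

Boundedness is preserved under crepant pull-back.

\begin{lem}\label{lem:pull}
Consider a bounded set of marked contractions $(f\colon V\to Y,H)$ satisfying condition (i) above. Then the marked contractions $(f\circ\pi\colon W\to Y,H)$, where $\pi\colon W\to V$ is a birational contraction with $W$ canonical and $K_W\sim 0$, also form a bounded set.
\end{lem}

\begin{proof}
We use the birational case of Birkar's theorem on Fano type fibrations \cite{Bir}, see also \cite[Thm.\ 2.4]{XuRC}. It says the following. Fix $n,r$ and $\epsilon,\delta>0$. Consider the projective $\epsilon$-lc pairs $(W,B)$ of dimension $n$, with non-zero coefficients at least $\delta$, for which there are a birational contraction $\pi\colon W\to V$ with $K_W+B\sim_\QQ\pi^*N$ and a very ample divisor $L'$ on $V$ with $L'^n\leq r$ and $L'-N$ ample. Then the couples $(W,\Supp B)$ are log bounded.

Take $N=\frac12f^*H$, $B=\pi^*N$, and $L'=L+f^*H$, with $L$ as in (\ref{eqn:bdd}). As $H$ is general, $(W,B)$ is $\frac12$-lc. The divisor $L'$ is very ample and $L'-N$ is ample. Finally, the Khovanskii--Teissier inequality gives
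$$L'^n\leq (L'\cdot L^{n-1})^n/(L^n)^{n-1}\leq(2c)^n.$$
So the couples $(W,\Supp\pi^*f^*H)$ are log bounded.
\end{proof}

\subsection{}\label{sec:base} Let $X\to Y$ be a fibration of a Calabi--Yau variety. Then $Y$ is rationally connected. This follows from \cite[Thm.\ 14]{KL}, see \cite[Cor.\ 5.1]{BDCS} and, for singular $X$, \cite[Sect.\ 2]{FX}. By \cite[Thm.\ 0.2]{Amb}, there is an effective $\QQ$-divisor $\Delta$ such that $(Y,\Delta)$ is klt and $K_Y+\Delta\sim_\QQ0$. For such pairs we have \cite[Thm.\ 1.3 and 1.5]{XuRC}.

\begin{thm}[Xu]\label{thm:Xu}
Assume that projective lc pairs of dimension at most $d$ with pseudo-effective log canonical divisor have good minimal models. Consider the projective klt pairs $(Y,\Delta)$ of dimension $d$ with $Y$ rationally connected and $K_Y+\Delta\sim_\QQ0$.
\begin{itemize}
\item[(i)] If $Y$ is $\QQ$-factorial, then $\Aut(Y,\Delta)$ acts on the cone of effective nef classes with a rational polyhedral fundamental domain.
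\item[(ii)] The pairs whose coefficients lie in a fixed set of rational numbers satisfying the descending chain condition are log bounded.
\end{itemize}
\end{thm}

\begin{remark}\label{rem:gmm}
The assumption is classical for $d\leq3$. In every dimension it is the content of \cite[Thm.\ 11.1]{OAI}, of which a shorter proof is given in \cite{HJL}. It enters this paper only through Theorem \ref{thm:Xu}, which is applied with $d\leq n-1$. Thus, our results for fourfolds are independent of \cite{OAI,HJL}.
\end{remark}

\section{Finiteness of fibrations in curves and surfaces}\label{sec:small}

For fibres of dimension at most two, all crepant models of $X$ can be treated at once.

\begin{prop}\label{prop:small}
Let $X$ be a Calabi--Yau variety. Then there are only finitely many isomorphism classes of fibrations $X'\to Y$ of relative dimension at most two, where $X'$ is a crepant model of $X$. In particular, the fibrations of $X$ of relative dimension at most two form finitely many $\Aut(X)$-orbits.
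\end{prop}

\subsection{} In this subsection, $f\colon X\to Y$ is a fibration of relative dimension at most two, and $X$ is a $\QQ$-factorial terminal Calabi--Yau variety of dimension $n$. The singular locus of $X$ has codimension at least three. So the general fibre $F$ is smooth with $K_F\sim0$, i.e.\ it is an elliptic curve, an abelian surface, or a K3 surface.

Recall the canonical bundle formula $K_X\sim_\QQ f^*(K_Y+B_Y+M_Y)$, cf.\ \cite{Amb}. The discriminant $B_Y$ is effective. Its coefficient along a prime divisor $P$ is $1-t_P$, where $t_P$ is the log canonical threshold of $f^*P$ over the generic point of $P$. On a sufficiently high resolution $Y'\to Y$, the corresponding divisors satisfy $K_{Y'}+B_{Y'}+M_{Y'}\sim_\QQ0$, and $(Y',B_{Y'})$ is sub-klt. We need \cite[Thm.\ A and C]{EFGMS} in the following form.\footnote{In (i) the fibration is part of the data that is bounded. This is how Theorem A of \cite{EFGMS} is proved: first the base is bounded, then the family of fibres over it, and finally, for torus fibres, the Tate--Shafarevich twists. See the outline in Section 1.3 there.}

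\begin{thm}[Engel--Filipazzi--Greer--Mauri--Svaldi]\label{thm:EFGMS}
Fix $n$.
\begin{itemize}
\item[(i)] There are projective morphisms $\kx\to\ky\to T$ of schemes of finite type such that every $f$ as above is birational, as a fibration, to $\kx_t\to\ky_t$ for some closed point $t\in T$.
\item[(ii)] There is an integer $I\geq2$ such that, for every $f$, the divisor $IM_{Y'}$ is base point free on a suitable model $Y'$.
\end{itemize}
\end{thm}

The next two lemmas extract the numerical bounds that Theorem \ref{thm:Zhu} requires.

\begin{lem}\label{lem:base}
There is a constant $r=r(n)$ such that $Y$ carries a very ample divisor $H$ with $H^{\dim Y}\leq r$.
\end{lem}

\begin{proof}
Let $G\in|IM_{Y'}|$ be general, and let $\Delta$ be the push-forward of $B_{Y'}+\frac1IG$ to $Y$. By Bertini's theorem, $(Y',B_{Y'}+\frac1IG)$ is sub-klt. Its log canonical divisor is $\QQ$-linearly trivial, so it is the crepant pull-back of $(Y,\Delta)$. Hence, $(Y,\Delta)$ is klt and $K_Y+\Delta\sim_\QQ0$.

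Each coefficient of $\Delta$ is either $1/I$ or of the form $1-t_P$. Since $f^*P$ has integral coefficients, the numbers $t_P$ lie in a set that depends only on $n$ and satisfies the ascending chain condition \cite[Thm.\ 1.1]{HMX}. As $Y$ is rationally connected, Theorem \ref{thm:Xu} (ii) applies.
\end{proof}

\begin{lem}\label{lem:fibre}
There is a constant $v=v(n)$ such that $X$ carries a linear system $\Lambda$ of Weil divisors without fixed components whose members $A$ satisfy $0<\vol(A|_F)\leq v$.
\end{lem}

\begin{proof}
In Theorem \ref{thm:EFGMS} (i) we may assume that $\kx\subset\PP^N\times T$. The fibres of $\kx\to\ky$ then have degree at most some $\delta$. Let $\Lambda$ be the linear system without fixed components that defines the birational map $X\dashrightarrow\kx_t\subset\PP^N$. Its restriction to the general fibre $F$ has no fixed components, and it maps $F$ birationally onto a variety of degree at most $\delta$. If $F$ is a curve, this proves the assertion.

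Suppose that $F$ is a surface. Then $C\coloneqq A|_F$ is nef. Resolve the base points of $\Lambda|_F$ by a sequence of point blow-ups $\mu\colon S\to F$, and let $E_i$ be the total transforms of the exceptional curves. The moving part of $\mu^*C$ is
$$P=\mu^*C-\sum m_iE_i,\qquad m_i\geq0,\qquad 0<P^2\leq\delta.$$
A general member of the corresponding linear system is smooth and birational to an integral projective curve of degree at most $\delta$. Its genus $\gamma$ therefore satisfies $2\gamma-2\leq\delta^2$. As $K_F\sim0$, we have $K_S\sim\sum E_i$, and adjunction gives
$$\sum m_i=K_S\cdot P=2\gamma-2-P^2\leq\delta^2.$$
Hence, $\vol(C)=C^2=P^2+\sum m_i^2$ is positive and at most $\delta+\delta^4$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:small}} The last ingredient is the relative cone conjecture in relative dimension at most two. We use the main theorem of \cite{MS}, see also \cite{Kaw,FHS,LiRel}.

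\begin{thm}[Moraga--Stark]\label{thm:MS}
Let $W\to Y$ be a fibration of relative dimension at most two, with $W$ $\QQ$-factorial and klt and $K_W$ numerically trivial over $Y$. Then, up to isomorphism over $Y$, only finitely many varieties are targets of a contraction over $Y$ from a small $\QQ$-factorial modification of $W$ over $Y$.
\end{thm}

Let $X'\to Y$ be as in the proposition, and choose a minimal model $X''\to X'$. It is a Calabi--Yau variety by Section \ref{sec:conv}. Lemmas \ref{lem:base} and \ref{lem:fibre}, applied to $X''\to Y$, provide a very ample divisor $H$ on $Y$ and an effective divisor $A$ on $X''$.

For small rational $\epsilon>0$, the pair $(X'',\epsilon A)$ is klt, and $K_{X''}+\epsilon A\sim_\QQ\epsilon A$ is big over $Y$. By \cite{BCHM}, it has a good minimal model $W$ and a log canonical model $V$ over $Y$:
$$X''\dashrightarrow W\stackrel{\pi}{\longrightarrow}V\longrightarrow Y.$$
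As $A$ moves without fixed components, the first map contracts no divisor. So $W$ is a small $\QQ$-factorial modification of $X''$ over $Y$, and it is again a minimal model of $X$. The morphism $\pi$ is birational, and $V$ is canonical with $K_V\sim0$.

The transform $A_V$ of $A$ is a $\QQ$-Cartier Weil divisor that is ample over $Y$. The relative section rings of $A$ and $A_V$ agree, so the volume of $A_V$ on the general fibre is at most $v$. By Theorem \ref{thm:Zhu}, the marked fibrations $(V\to Y,H)$ form a bounded set as $X'\to Y$ varies. By Lemma \ref{lem:pull}, so do the $(W\to Y,H)$.

All the varieties $W$ are isomorphic in codimension one. Hence, Proposition \ref{prop:finite} leaves only finitely many isomorphism classes of fibrations $W\to Y$. For each of them, Theorem \ref{thm:MS} leaves only finitely many possibilities for $X'\to Y$.

For the last assertion, note that an isomorphism between two fibrations of $X$ is given by an automorphism of $X$.\qed

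\section{Automorphisms of the base and faces of the nef cone}\label{sec:face}

Throughout this section, $g\colon X\to Z$ is a fixed fibration of a Calabi--Yau variety, of any relative dimension. Let
$$G_0\subset G\subset\GL(N^1(Z))$$
be the images of $\Aut(X,g)$ and of $\Aut(Z)$.

\subsection{} We first show that, up to finite index, the action of $\Aut(Z)$ on $N^1(Z)$ is induced by automorphisms of $X$.

\begin{prop}\label{prop:lift}
The subgroup $G_0\subset G$ has finite index.
\end{prop}

\begin{proof}
Fix an ample Cartier divisor $A$ on $X$ and a very ample divisor $H$ on $Z$, with class $h\in N^1(Z)$. Consider the marked fibrations
$$(g\colon X\to Z,\ \psi^*H),\qquad\psi\in\Aut(Z).$$
Neither the volume of $A$ on the general fibre nor $(\psi^*H)^{\dim Z}$ depends on $\psi$. By Theorem \ref{thm:Zhu} and Proposition \ref{prop:finite}, the classes $g^*\psi^*h$ fall into finitely many $\Aut(X)$-orbits.

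Suppose that $\varphi\in\Aut(X)$ satisfies $\varphi^*g^*\psi_1^*h=g^*\psi_2^*h$. Then $g\circ\varphi$ and $g$ contract the same curves, so $\varphi$ descends to an automorphism $\psi$ of $Z$. As $g^*$ is injective, $\psi^*\psi_1^*h=\psi_2^*h$. Hence, $G_0$ has finitely many orbits on $G\cdot h$.

The stabilizer of $h$ in $G$ preserves a lattice. It also preserves the set $\Nef(Z)\cap(2h-\Nef(Z))$, which is compact with non-empty interior. So the stabilizer is finite, and the assertion follows.
\end{proof}

\subsection{} Theorem \ref{thm:Xu} (i) does not apply directly to $Z$, which need not be $\QQ$-factorial. To get around this, we use a result of Looijenga \cite[Prop.\ 4.1]{Loo}. Let $C$ be an open convex cone whose closure contains no line, and let $C^+$ be the convex hull of the rational points of its closure. Let a group act linearly, preserving $C$ and a lattice. If the translates of a rational polyhedral cone in $C^+$ cover $C$, then the translates of some rational polyhedral cone in $C^+$ cover $C^+$.

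\begin{lem}\label{lem:coneZ}
There is a rational polyhedral cone $\Pi_Z\subset\Nef^+(Z)$ with $G\cdot\Pi_Z=\Nef^+(Z)$.
\end{lem}

\begin{proof}
Choose $\Delta$ on $Z$ as in Section \ref{sec:base}, and let $\nu\colon(Z',\Delta')\to(Z,\Delta)$ be a small $\QQ$-factorialization. By the relative base point free theorem, $\nu^*N^1(Z)$ is the space of classes that vanish on all curves contracted by $\nu$. Put $\Gamma\coloneqq\Aut(Z',\Delta')$, and let $\Sigma$ be a fundamental domain as in Theorem \ref{thm:Xu} (i).

For each face $\sigma$ of $\Sigma$ choose, if possible, an element $\gamma_\sigma\in\Gamma$ such that the relative interior of $\gamma_\sigma(\sigma)$ meets $\nu^*\Amp(Z)$. A curve contracted by $\nu$ is non-negative on $\gamma_\sigma(\sigma)$ and vanishes at a point of its relative interior, so it vanishes on the whole cone. Thus,
$$\gamma_\sigma(\sigma)=\nu^*\sigma_Z$$
for a rational polyhedral cone $\sigma_Z\subset\Nef(Z)$. As $\sigma_Z$ contains an ample class, its relative interior consists of ample classes.

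Now let $a\in\Amp(Z)$. Then $\nu^*a=\gamma(x)$ for some $\gamma\in\Gamma$ and some $x$ in the relative interior of a face $\sigma$. In particular, $\gamma_\sigma$ is defined. The automorphism $\gamma_\sigma\gamma^{-1}$ sends $\nu^*a$ to $\nu^*a'$, where $a'\in\sigma_Z$ is ample. It therefore permutes the curves contracted by $\nu$, and so it descends to an automorphism of $Z$ that sends $a$ to $a'$.

Hence, the $G$-translates of the rational polyhedral cone $\sum_\sigma\sigma_Z$ cover $\Amp(Z)$. We conclude by Looijenga's result.
\end{proof}

\subsection{Proof of Theorem \ref{thm:face}} By Proposition \ref{prop:lift}, we can write $G=G_0\gamma_1\cup\ldots\cup G_0\gamma_s$. Put
$$\Pi\coloneqq\gamma_1(\Pi_Z)+\cdots+\gamma_s(\Pi_Z)\subset\Nef^+(Z).$$
This cone is rational polyhedral, and $G_0\cdot\Pi=\Nef^+(Z)$ by Lemma \ref{lem:coneZ}.

A fibration that factors through $g$ is of the form $q\circ g$ for a contraction $q\colon Z\to Y$. Let $H$ be ample on $Y$. After applying an element of $\Aut(X,g)$, the class of $q^*H$ lies in the relative interior of a face of $\Pi$. All classes in the relative interior of a given face vanish on the same curves, so this face determines $q$. Hence, the number of orbits is at most the number of faces of $\Pi$.\qed

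\section{Finiteness via joins of fibrations}\label{sec:join}

We now compare the different fibrations of one variety.

\subsection{} Let $\kf$ be a non-empty set of contractions of a normal projective variety $X$. For each $f\in\kf$, choose the pull-back $D_f$ of an ample class. Pick $f_1,\ldots,f_r\in\kf$ such that $D_{f_1},\ldots,D_{f_r}$ span the same subspace of $N^1(X)$ as all the $D_f$. The \emph{join} of $\kf$ is the contraction obtained from the Stein factorization of
$$(f_1,\ldots,f_r)\colon X\to Y_1\times\cdots\times Y_r.$$
It contracts a curve if and only if every $f\in\kf$ does. So it is independent of the choices, and every $f\in\kf$ factors through it. We denote it by $\bigvee\kf=f_1\vee\cdots\vee f_r$.

\begin{prop}\label{prop:dich}
Let $X$ be a normal projective variety of dimension $n$. Let $\kf$ be a non-empty set of fibrations of $X$ whose bases have dimension at most $m$. Then one of the following holds.
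\begin{itemize}
\item[(i)] All members of $\kf$ factor through one fibration of $X$.
\item[(ii)] Every member of $\kf$ factors through a fibration of $X$ of relative dimension at most $m$.
\end{itemize}
\end{prop}

\begin{proof}
Write $\bigvee\kf=f_1\vee\cdots\vee f_r$. If this is a fibration, then (i) holds. Otherwise, it is birational. Given $f\in\kf$, consider
$$g_j\coloneqq f\vee f_1\vee\cdots\vee f_j\colon X\to Z_j,\qquad 0\leq j\leq r.$$
Then $0<\dim Z_0<n$ and $\dim Z_r=n$. Since $Z_{j+1}$ is finite over a subvariety of $Z_j\times Y_{j+1}$, we have
$$\dim Z_j\leq\dim Z_{j+1}\leq\dim Z_j+m.$$
Let $j$ be the largest index with $\dim Z_j<n$. Then $g_j$ is a fibration of relative dimension at most $m$, and $f$ factors through it.
\end{proof}

\begin{cor}\label{cor:swap}
Let $X$ be a Calabi--Yau variety and $m\geq1$. Suppose that the fibrations of $X$ of relative dimension at most $m$ form finitely many $\Aut(X)$-orbits. Then so do the fibrations whose base has dimension at most $m$.
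\end{cor}

\begin{proof}
Apply Proposition \ref{prop:dich} to the set $\kf$ of all fibrations with base of dimension at most $m$. In either case, there are finitely many fibrations $g_1,\ldots,g_s$ such that every $f\in\kf$, after composition with an automorphism of $X$, factors through some $g_i$. Now apply Theorem \ref{thm:face} to each $g_i$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:all}} The fibrations with $\dim Y\geq n-2$ form finitely many orbits by Proposition \ref{prop:small}. By Corollary \ref{cor:swap} with $m=2$, so do those with $\dim Y\leq2$. This proves Theorem \ref{thm:all}. For $n\leq5$, every fibration is of one of these two kinds, which proves Theorem \ref{thm:main}.\qed

\medskip

In terms of cones, the result takes the following form.

\begin{cor}
Let $X$ be a Calabi--Yau variety of dimension at most five. Then there is a rational polyhedral cone in $\Nef^+(X)$ whose $\Aut(X)$-translates contain the class of every semiample divisor that is not big.
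\end{cor}

\begin{proof}
Let $g_i\colon X\to Z_i$, $i=1,\ldots,s$, represent the orbits of fibrations, and let $\Pi_i\subset\Nef^+(Z_i)$ be as in Theorem \ref{thm:face}. A non-zero semiample class that is not big is the pull-back of an ample class under a fibration. So the cone $\sum g_i^*\Pi_i$ has the required property.
\end{proof}

\subsection{} Joins also restrict the shape of a possible counterexample in higher dimension.

\begin{prop}\label{prop:remaining}
Let $X$ be a Calabi--Yau variety whose fibrations form infinitely many $\Aut(X)$-orbits. Then there are an integer $k\geq3$ and fibrations $f_i\colon X\to Y_i$, $i\geq1$, of relative dimension $k$ and in pairwise distinct orbits, such that:
\begin{itemize}
\item[(i)] every contraction of $X$ is either constant or generically finite on the general fibre of $f_i$;
\item[(ii)] for $i\neq j$, the morphism $(f_i,f_j)\colon X\to Y_i\times Y_j$ is generically finite onto its image.
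\end{itemize}
\end{prop}

\begin{proof}
Let $k$ be the smallest relative dimension for which there are infinitely many orbits. Then $k\geq3$ by Proposition \ref{prop:small}. By the minimality of $k$ and Theorem \ref{thm:face}, the fibrations that factor through a fibration of relative dimension less than $k$ form finitely many orbits. Let $\kp$ be the set of all other fibrations of relative dimension $k$. It consists of infinitely many orbits.

Let $f\in\kp$, and let $p$ be any contraction of $X$. As $f$ factors through $f\vee p$, the relative dimension of $f\vee p$ is $k$ or $0$. This is (i).

Call two members of $\kp$ \emph{parallel} if they have the same general fibres, i.e.\ if they define the same subfield of $\CC(X)$. The join of a class of parallel fibrations still has these general fibres, so it is a fibration. By Theorem \ref{thm:face}, each class therefore meets only finitely many orbits. Hence, we can choose $f_1,f_2,\ldots\in\kp$ inductively so that no two are parallel or lie in the same orbit. For $i\neq j$, the map $f_j$ is not constant on the general fibre of $f_i$, and (ii) follows from (i).
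\end{proof}

\begin{cor}\label{cor:67}
Let $X$ be a Calabi--Yau variety of dimension $n$ with a contraction $p\colon X\to B$, where $b\coloneqq\dim B\leq2$. If $n\leq5+b$, then the fibrations of $X$ form finitely many $\Aut(X)$-orbits.
\end{cor}

\begin{proof}
Otherwise, choose $k$, $f_1$, and $f_2$ as in Proposition \ref{prop:remaining}. Since $b<k$, the contraction $p$ is constant on the general fibres of $f_1$ and $f_2$. So the subfields $\CC(Y_1)$ and $\CC(Y_2)$ of $\CC(X)$ both contain $\CC(B)$, and each has transcendence degree $n-k-b$ over it. By (ii), the field $\CC(X)$ is algebraic over their compositum. Therefore, $n-b\leq2(n-k-b)$, which gives $n\geq2k+b\geq6+b$, a contradiction.
\end{proof}

\begin{remark}
The case $b=0$ gives Theorem \ref{thm:main} again, and the proof shows that $k\leq n/2$ in Proposition \ref{prop:remaining}. The first case that we leave open is thus that of a sixfold with infinitely many fibrations in threefolds, any two of which have general fibres meeting in a finite set. Our arguments also say nothing about the birational contractions of $X$, whose finiteness up to automorphisms is a further prediction of the cone conjecture.
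\end{remark}

\end{document}
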